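\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}

\title{Sharp bounds on the vertical deviations of torus homeomorphisms homotopic to Dehn twists}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $f$ be a torus homeomorphism homotopic to the Dehn twist $(x,y)\mapsto(x+ky,y)$, with vertical rotation interval $[a,b]$. We prove that the rise of a point in $n$ iterates exceeds the largest rise in one iterate by at most $(n-1)b+2+2/|k|$, and that the symmetric bound holds for descents. Nothing is assumed about $a$ and $b$, and the constant is optimal for every even $k$. This gives a strong form of Boyland's conjecture in these homotopy classes, and an irrational circle factor whenever the interval is a single irrational number. In the homotopy class of the identity, the same method bounds the deviations normal to any side of rational slope of the rotation set. With a theorem of Passeggi and Sambarino, this proves the remaining case of the Franks--Misiurewicz conjecture: a rotation segment of rational slope contains rational points.
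\end{abstract}

\section{Introduction and main results}

A torus homeomorphism homotopic to a Dehn twist has a vertical rotation interval, which controls the vertical motion of orbits up to an error $o(n)$ in $n$ iterates. Is this error always bounded? Addas-Zanata, Tal and Garcia \cite{ATG} proved that it is when the interval is a single rational number, and more generally at a rational endpoint. Their bound depends on both the vertical and the horizontal displacement of a suitable iterate. Corr\^ea and Kocsard \cite{CK} have announced, for a paper in preparation, that the error is also bounded when the interval is a single irrational number. We know of no earlier result for homeomorphisms at an irrational endpoint of a nondegenerate interval.

For maps homotopic to the identity, deviations are bounded when the rotation set has interior (Addas-Zanata \cite{AZ} in class $C^{1+\epsilon}$, Le Calvez and Tal \cite{LT} in general). Transverse deviations are bounded when it is a segment of rational slope through rational points (Guelman, Koropecki and Tal \cite{GKT} for area-preserving maps, D\'avalos \cite{Da} in general), and when it is a segment and the map is minimal (Kocsard \cite{Ko}). Our argument needs neither periodic points nor minimality. We first fix the notation.

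\medskip
\noindent{\large\bf Definitions:}
\begin{enumerate}
\item The coordinates of $z\in\R^2$ are $x(z)$ and $y(z)$. We put $S(x,y)=(x+1,y)$ and $T(x,y)=(x,y+1)$. The cylinder is $\R^2/S$, and its subsets are identified with the $S$-invariant subsets of the plane.

\item For $k\in\Z$, let $DT_k$ be the set of lifts $F:\R^2\to\R^2$ of the torus homeomorphisms $f$ homotopic to $(x,y)\mapsto(x+ky,y)$. Thus $FS=SF$ and $FT=S^kTF$. The case $k=0$ is the class of the identity.

\item The vertical displacement $\phi_n(z)=y(F^nz)-y(z)$ is a function on the torus. The vertical rotation interval is $\rho_V(F)=[a,b]$, where
\[
a=\lim_{n\to\infty}\tfrac1n\min\phi_n,\qquad b=\lim_{n\to\infty}\tfrac1n\max\phi_n .
\]
By subadditivity, $\max\phi_n\ge nb$ for all $n\ge1$. The vertical rotation number of an $f$-invariant probability $\nu$ is $\int\phi_1\,d\nu$, and these numbers fill $[a,b]$.

\item For $k=0$, $\rho(F)\subset\R^2$ denotes the rotation set of Misiurewicz and Ziemian \cite{MZ}. It is compact and convex, its vertical projection is $[a,b]$, and each of its extreme points is the rotation vector of an ergodic measure.
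\end{enumerate}

The main result says that, up to an additive constant at most $4$, the largest deviation is already attained by the first iterate.

\begin{theorem}\label{main}
Let $k\ne0$, $F\in DT_k$, $\rho_V(F)=[a,b]$ and $C_k=2+2/|k|$. For all $z\in\R^2$ and $n\ge1$,
\[
\min\phi_1+(n-1)a-C_k\ \le\ \phi_n(z)\ \le\ \max\phi_1+(n-1)b+C_k .
\]
\end{theorem}

In particular, if one orbit segment rises and another falls by more than $\max|\phi_1|+4$, then $0$ is interior to $\rho_V(F)$. This is the criterion of \cite[Theorem 3]{ATG}, with a threshold that no longer involves the horizontal displacement.

\begin{theorem}\label{sharp}
Let $k\neq0$ and $q=\lceil |k|/2\rceil$. In Theorem \ref{main}, $C_k$ cannot be replaced by a number smaller than $2+1/q$, even for maps with $\rho_V(F)=\{1/q\}$. So $C_k$ is optimal for every even $k$.
\end{theorem}

For odd $k$ the best constant lies between $2+2/(|k|+1)$ and $2+2/|k|$, and we do not determine it.

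The first corollary contains the statement announced in \cite{CK}. It applies to every minimal $f$, by \cite[Theorem 1]{ATG}.

\begin{corollary}\label{factor}
Let $k\ne0$, $F\in DT_k$ and $\rho_V(F)=\{\alpha\}$. Then $|\phi_n-n\alpha|\le\max|\phi_1-\alpha|+C_k$ for all $n\in\Z$. If $\alpha$ is irrational, $f$ is semiconjugate to the circle rotation of angle $\alpha$.
\end{corollary}

The second gives Boyland's conjecture for any value of the mean rotation number. The area-preserving case with mean zero is \cite[Corollary 2]{ATG}.

\begin{corollary}\label{boyland}
Let $k\ne0$ and $F\in DT_k$. If an invariant probability has vertical rotation number $b$, then $|\phi_n-nb|\le\max\phi_1-b+C_k$ on its support, for all $n\geq 1$. The symmetric statement holds for $a$. Hence, if $a<b$, every invariant probability of full support has its vertical rotation number in $]a,b[$.
\end{corollary}

When $k=0$, two rotation vectors at the same extreme height can take the place of the twist.

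\begin{theorem}\label{identity}
Let $F\in DT_0$ and suppose that $\rho(F)\cap\{y=b\}$ is a nondegenerate segment. Then $\sup_{n\ge1}(\max\phi_n-nb)<\infty$.
\end{theorem}

Franks and Misiurewicz \cite{FM} conjectured that a nondegenerate rotation segment has a rational endpoint if its slope is irrational, and contains a rational point if its slope is rational. For irrational slope, an interior rational point is excluded in \cite{LT}, and Avila has announced an example with no rational point (see \cite{PS}). For rational slope, Koropecki, Passeggi and Sambarino \cite{KPS} treated extensions of irrational rotations. Passeggi and Sambarino \cite{PS} then showed that a counterexample must have unbounded transverse deviations. Theorem \ref{identity} rules this out.

\begin{corollary}\label{FM}
If $F\in DT_0$ and $\rho(F)$ is a nondegenerate segment of rational slope, then $\rho(F)$ contains points of $\mathbb Q^2$.
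\end{corollary}

Section 2 builds two families of sets and compares the horizontal speeds at which $F$ moves their extremities. Section 3 contains the proofs of the results above.

\section{Basic tools}

\subsection{Lines and positions}

By a \emph{line} we mean a lift to the plane of a properly embedded copy of $\R$ in the cylinder, going from the lower end to the upper end. The translates $S^j\lambda$ of a line are disjoint, and each has a left side and a right side, the latter containing $S^{j+1}\lambda$. The \emph{position} $P(\lambda,z)$ is the largest $j\in\Z$ such that $z$ lies on $S^j\lambda$ or to its right. Clearly
\[
P(\lambda,Sz)=P(\lambda,z)+1,\qquad P(F\lambda,Fz)=P(T\lambda,Tz)=P(\lambda,z).
\]
The function $P(\lambda,\cdot)$ is locally constant off the translates of $\lambda$, and takes the values $j-1$ and $j$ near $S^j\lambda$. If $\lambda$ coincides with $\{x=x_0\}$ in an open upper or lower half-plane, then $P(\lambda,z)=\lfloor x(z)-x_0\rfloor$ in that half-plane.

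\begin{lemma}\label{two}
Let $V$ be a closed subset of the cylinder and $D$ a component of its complement. Let $\lambda,\lambda'$ be lines with marked points $w,w'$. Suppose that their parts from the marked points onwards lie in $V$, and that their parts before the marked points miss $V$ and lie in $\{y\le h\}$. Then, on $D\cap\{y>h\}$, the values of $\Delta=P(\lambda,\cdot)-P(\lambda',\cdot)$ lie in a set of two consecutive integers.
\end{lemma}

\begin{proof}
The function $\Delta$ is defined on the cylinder, which we compactify to a sphere by adding its ends. There $\lambda-\lambda'$ is a $1$-cycle. For $z,z'$ off this cycle, $\Delta(z')-\Delta(z)$ is its algebraic intersection number with any path from $z$ to $z'$.

Write $\lambda=r+u$ and $\lambda'=r'+u'$, where $r,r'$ are the lower parts and $u,u'$ the upper parts, ends included. If $w\ne w'$ in the cylinder, choose a simple arc $\gamma\subset u\cup u'$ from $w$ to $w'$ and a simple arc $\gamma'\subset r\cup r'$ from $w'$ to $w$. They meet only at their endpoints, so $\gamma+\gamma'$ is a Jordan curve. If $w=w'$, put $\gamma=\gamma'=0$. We obtain a sum of three cycles,
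\[
\lambda-\lambda'=(\gamma+\gamma')+(u-u'-\gamma)+(r-r'-\gamma').
\]
Two points of $D\cap\{y>h\}$ are joined by a path in $D$, which misses the second cycle, and by a path in $\{y>h\}$, which misses the third. The first cycle contributes $0$ or $\pm1$.
\end{proof}

\begin{lemma}\label{recip}
Let $\Gamma^-$ and $\Gamma^+$ be disjoint essential simple closed curves in the cylinder, with $\Gamma^-$ below $\Gamma^+$. Let $\lambda,\mu$ be lines with marked points $w\in\Gamma^-$ and $z\in\Gamma^+$, respectively. Suppose that
\begin{itemize}
\item $\lambda$ is strictly below $\Gamma^-$ before $w$, and never below it afterwards;
\item $\mu$ is strictly above $\Gamma^+$ after $z$, and never above it before;
\item the part of $\lambda$ from $w$ onwards and the part of $\mu$ up to $z$ are disjoint in the cylinder.
\end{itemize}
Then $P(\lambda,z)+P(\mu,w)=-1$.
\end{lemma}

\begin{proof}
Work in the plane, with $\Gamma^\pm$ oriented from left to right. Follow $\mu$ backwards from $z$ to its first point $z^*$ on $\Gamma^-$, and $\lambda$ forwards from $w$ to its first point $w^*$ on $\Gamma^+$. The first arc misses all translates of $\lambda$, and the half-plane below $\Gamma^-$ is cut by $S^j\lambda$ along a single ray ending at $S^jw$. So $z$ is to the right of $S^j\lambda$ if and only if $z^*$ comes after $S^jw$ on $\Gamma^-$. Likewise, $S^jw$ is to the left of $\mu$ if and only if $S^jw^*$ comes before $z$ on $\Gamma^+$.

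The arcs from $z$ to $z^*$ and from $S^jw$ to $S^jw^*$ are disjoint and cross the strip between $\Gamma^-$ and $\Gamma^+$, so these two conditions are equivalent. Thus $P(\lambda,z)\ge j$ if and only if $P(\mu,w)+j\le-1$.
\end{proof}

\subsection{On the sets $U_t$ and $V_t$}

Fix $F\in DT_k$, with any $k\in\Z$, and a number $\beta>b$. Put
\[
L=\max_{n\ge0}\,(\max\phi_n-n\beta),\qquad d=\max(0,\max\phi_1-\beta).
\]
The first maximum exists because $\phi_n\le n\beta$ for large $n$. In the rest of this section we assume that $L>d+2$. For $t\in\R$ define
\[
U_t=\bigcup_{n\ge0}F^n\{y\le t-L-n\beta\},\qquad V_t=\bigcup_{n\ge0}F^{-n}\{y\ge t+L+n\beta\}.
\]
Unions of iterates of a half-cylinder go back to Birkhoff and are used in \cite{ATG}. The shift by $n\beta$ appears in J\"ager's construction of circloids \cite{Ja}, and in the sub-actions of ergodic optimization. Here it matters that $\beta$ is strictly larger than $b$. The terms with large $n$ are then contained in the first one, so the unions are finite and have extreme points.

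The sets $U_t,V_t$ are closed and connected, $U_t$ increases with $t$ and $V_t$ decreases. Directly from the definitions,
\begin{gather*}
U_t\subset\{y\le t\},\qquad V_t\subset\{y\ge t\},\qquad U_{t+1}=TU_t,\qquad V_{t+1}=TV_t,\\
FU_t\subset U_{t+\beta},\qquad F^{-1}V_{t+\beta}\subset V_t,\qquad U_s\cap V_t=\emptyset\ \text{ if }s-t<L.
\end{gather*}
For the last property, a common point would lie on an orbit segment with $\phi_n-n\beta\ge 2L-(s-t)>L$.

Let $\cD_t$ be the component of the complement of $V_t$ containing $\{y<t\}$, and $\cE_t$ the component of the complement of $U_t$ containing $\{y>t\}$. Then
\begin{equation}\label{inv}
F\cD_t\subset\cD_{t+\beta},\qquad F^{-1}\cE_{t+\beta}\subset\cE_t,
\end{equation}
and $U_s\subset\cD_t$, $V_t\subset\cE_s$ whenever $s-t<L$.

Let $w_t$ be a lowest point of $V_t$ and $z_t$ a highest point of $U_t$, both with abscissa in $[0,1[$. If $\phi_n(z)-n\beta=L$, then $z\in V_{y(z)}$ and $F^nz\in U_{y(F^nz)}$. Translating $z$ vertically by integers and using monotonicity, we get
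\[
t\le y(w_t)<t+1,\qquad t-1<y(z_t)\le t .
\]
Since $L>1$, the point $w_t$ belongs to a term of $V_t$ with $n\ge1$. Let $\lambda_t$ be the line formed by the downward vertical ray from $w_t$ and the $F^{-n}$-image of the upward vertical ray from $F^nw_t$. Its upper part lies in $F^{-1}V_{t+\beta}\subset V_t$.

In the same way, let $\mu_t$ be formed by the upward vertical ray from $z_t$ and the $F^n$-image of the downward vertical ray from $F^{-n}z_t$, for a suitable $n\geq1$. Its lower part lies in $FU_{t-\beta}\subset U_t$. We make these choices for $t\in[0,1[$, extend them to all $t$ by applying $T$, and write
\[
P_t=P(\lambda_t,\cdot),\qquad Q_t=P(\mu_t,\cdot).
\]

Conjugating $F^{-1}$ by $(x,y)\mapsto(x,-y)$ leaves $k,b,L,d$ unchanged and exchanges the two families. So every statement about one family has a mirror image about the other, and we prove only one of the two.

\subsection{The motion of positions}

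The numbers in the next lemma play the role of prime end rotation numbers.

\begin{lemma}\label{transport}
There are functions $\kappa,\kappa':\R\to\Z$, with $\kappa(t+1)=\kappa(t)+k$ and $\kappa'(t+1)=\kappa'(t)+k$, such that:
\begin{enumerate}
\item[(i)] if $Fz\in\cD_{t+\beta}$ and $y(Fz)>t+\beta+1+d$, then $P_{t+\beta}(Fz)-P_t(z)-\kappa(t)\in\{0,1\}$;
\item[(ii)] if $z\in\cE_t$ and $y(z)<t-1-d$, then $Q_{t+\beta}(Fz)-Q_t(z)-\kappa'(t)\in\{0,1\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The lines $\lambda_{t+\beta}$ and $F\lambda_t$, marked at $w_{t+\beta}$ and $Fw_t$, have their upper parts in $V_{t+\beta}$. Their lower parts miss $V_{t+\beta}$ and lie in $\{y\le t+\beta+1+d\}$. As $P_t(z)=P(F\lambda_t,Fz)$, Lemma \ref{two} gives $\kappa(t)$. Since $FT=S^kTF$,
\[
P_{t+1+\beta}(FTz)-P_{t+1}(Tz)=P_{t+\beta}(Fz)-P_t(z)+k,
\]
so we may take $\kappa(t+1)=\kappa(t)+k$. Part (ii) is the mirror statement.
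\end{proof}

The following comparison is the key step. Put $c(s,t)=P_t(z_s)$, so that $c(s+1,t+1)=c(s,t)$.

\begin{lemma}\label{key}
If $d+2<s-t<L$, then
\[
\bigl|c(s+\beta,t+\beta)-c(s,t)-\kappa(t)+\kappa'(s)\bigr|\le1 .
\]
\end{lemma}

\begin{proof}
Let $z=F^{-1}z_{s+\beta}$. We have $z_{s+\beta}\in\cD_{t+\beta}$ and $y(z_{s+\beta})>t+\beta+1+d$. We also have $w_t\in\cE_s$ and $y(w_t)<s-1-d$. So Lemma \ref{transport} gives $\epsilon,\epsilon'\in\{0,1\}$ with
\[
c(s+\beta,t+\beta)=P_t(z)+\kappa(t)+\epsilon,\qquad Q_{s+\beta}(Fw_t)=Q_s(w_t)+\kappa'(s)+\epsilon'.
\]
Now apply Lemma \ref{recip} twice, with $\lambda=\lambda_t$ and $\Gamma^-=\{y=y(w_t)\}$. First take $\mu=\mu_s$ and $\Gamma^+=\{y=y(z_s)\}$. Then take $\mu=F^{-1}\mu_{s+\beta}$ and $\Gamma^+=F^{-1}\{y=y(z_{s+\beta})\}$. In both cases $\Gamma^+\subset\{y>s-1-d\}$ lies above $\Gamma^-$, and the lower part of $\mu$ lies in $U_s$, which misses $V_t$. We obtain
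\[
c(s,t)=-1-Q_s(w_t),\qquad P_t(z)=-1-Q_{s+\beta}(Fw_t).
\]
The expression to be estimated therefore equals $\epsilon-\epsilon'$.
\end{proof}

\section{Proofs}

\subsection{Proof of theorem \ref{main}}

Conjugation by $z\mapsto-z$ preserves $k$ and exchanges the two inequalities, so we prove the upper one. Fix a rational $\beta>b$. We claim that $L\le d+C_k$. We may assume $L>d+2$, so that Section 2 applies.

Write $\beta=p/q$, not necessarily in lowest terms. Call an integer $j$ admissible if $d+2<j/q<L$. For such $j$, add the estimates of Lemma \ref{key} for $(s,t)=(i/q,(i-j)/q)$, $i=0,\dots,q-1$. The function $s\mapsto c(s,s-j/q)$ has period $1$, and adding $\beta$ permutes $\frac1q\Z/\Z$. Hence the terms in $c$ cancel, and
\[
|\Sigma_j-\Sigma'|\le q,\qquad\text{where}\quad \Sigma_j=\sum_{i=0}^{q-1}\kappa\Bigl(\frac{i-j}q\Bigr),\quad \Sigma'=\sum_{i=0}^{q-1}\kappa'\Bigl(\frac iq\Bigr).
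\]
But $\kappa(t+1)=\kappa(t)+k$ gives $\Sigma_{j+1}=\Sigma_j-k$. So two admissible integers differ by at most $2q/|k|$, which implies
\[
q(L-d-2)\le 2q/|k|+2 .
\]
For fixed $\beta$ the denominator $q$ can be taken arbitrarily large, and the claim follows.

Thus $\phi_n(z)-n\beta\le\max(0,\max\phi_1-\beta)+C_k$ for every rational $\beta>b$. Let $\beta$ decrease to $b$ and recall that $\max\phi_1\ge b$. \qed

\subsection{Proof of corollaries \ref{factor} and \ref{boyland}}

The bound in Corollary \ref{factor} follows from Theorem \ref{main} and $\phi_{-n}=-\phi_n\circ F^{-n}$. By \cite[Theorem A]{CK}, a homeomorphism homotopic to a nontrivial Dehn twist for which $|\phi_n-n\alpha|$ is uniformly bounded, with $\alpha$ irrational, is semiconjugate to the rotation of angle $\alpha$. This gives the second assertion.

Corollary \ref{boyland} follows from bounded deviations, as its analogue does in \cite{AZ,LT}. Let $M=\max\phi_1-b+C_k$ and $v=\sup_{n\ge0}(\phi_n-nb)$. Then $0\le v\le M$ and $v-v\circ f\ge\phi_1-b$. If $\int\phi_1\,d\nu=b$, both sides have integral zero, so they agree $\nu$-almost everywhere. Therefore $|\phi_n-nb|=|v-v\circ f^n|\le M$ almost everywhere, and by continuity $|\phi_n-nb|\le M$ on the support of $\nu$. If the support is the whole torus, this forces $a=b$. The endpoint $a$ is treated in the same way. \qed

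\subsection{Proof of theorem \ref{sharp}}

After conjugation by $(x,y)\mapsto(-x,y)$ we may assume $k>0$. We build a map which sends one vertical curve across another only in a thin band, and then lower the first curve and raise the second by a conjugacy.

\emph{The model.} Let $\theta=k/q\le2$ and $\eta=1/(10q)$. Let $\chi$ be the continuous function with $\chi(y+1)=\chi(y)+1$ which vanishes on $[\eta,1]$ and is affine on $[0,\eta]$. Let $g$ be the continuous function of period $1/q$ which equals $-\theta\chi$ on $[-\eta,2\eta]$ and is affine on $[2\eta,1/q-\eta]$. Thus $0\le g\le\theta$, with $g=\theta$ on $[-\eta,0]$ and $g=0$ on $[\eta,2\eta]$. The map
\[
G(x,y)=(x+g(y)+k\chi(y),\ y+1/q)
\]
belongs to $DT_k$ and preserves area. On the band $Z=\{-\eta\le y\le2\eta\}$ we have $qg+k\chi=0$, and so $G^q=T$ there.

Choose an essential simple closed curve $\Gamma_0$ of the cylinder, in the interior of $Z$, which meets $\{0\}\times[-\eta,0]$ only at height $-2\eta/3$ and $\{0\}\times[\eta,2\eta]$ only at height $5\eta/3$, and is horizontal near these two points. The curves $\Gamma_i=G^i\Gamma_0$ are disjoint and $\Gamma_{i+q}=T\Gamma_i$.

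Consider a maximal segment of $\ell_0=\{x=0\}$ on which $g=0$ or $g=2$. At the heights of such segments, $G$ acts on the cylinder as a vertical translation. So near the segment, $\bigcup_i\Gamma_i$ is a single horizontal arc, at some height $y_0$. Take the Hamiltonian $\pm(y-y_0)$ times a bump function of product form equal to $1$ near the segment, with the sign that pushes to the right where $g=0$ and to the left where $g=2$. Do this periodically for all such segments, and let $\Pi$ be the flow at a small positive time. Then $\Pi$ preserves area and each $\Gamma_i$, and $\Pi(0,y)=(e(y),y)$ with $0<g+e<2$ everywhere. Put
\[
G_1=G\Pi,\qquad \ell_1=\bigl\{\bigl(\tfrac12(g+e)(y),\ y+1/q\bigr):y\in\R\bigr\}.
\]
On the torus, $\ell_0$ and $\ell_1$ are disjoint closed curves. Moreover $G_1(0,y)\notin\ell_1$ for $y\in[\eta,1]$, since there $\frac12(g+e)+k\chi\notin\Z$.

\emph{A long orbit.} Let $u=(0,-\eta/3)\in\ell_0$, and let $v$ be the point of $\ell_1$ at height $1/q+4\eta/3$. Both lie in the open annulus between $\Gamma_0$ and $\Gamma_1$. The map $T^{-1}G_1^q$ preserves this annulus and its area. By Poincar\'e recurrence and connectedness, there are chains in it from $u$ to $v$ with arbitrarily small jumps. The usual $C^0$ closing argument, supported in the annulus, then gives $G_2\in DT_k$ arbitrarily close to $G_1$ such that, in the cylinder,
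\[
G_2\Gamma_i=\Gamma_{i+1}\ \text{ for all }i,\qquad G_2^{mq}u=T^mv\ \text{ for some }m\ge1.
\]
In particular $\rho_V(G_2)=\{1/q\}$.

After a conjugacy preserving $y$, we may assume that $\ell_1=\{x=1/2\}$. Take thin disjoint vertical annuli $N_0,N_1$ around $\ell_0,\ell_1$, and $G_2$ close to $G_1$. Then, whenever $z\in N_0$ and $G_2z\in N_1$, an integer vertical translate of $z$ satisfies
\begin{equation}\label{zone}
y(z)\ge0,\qquad y(G_2z)\le 1/q+7\eta/6 .
\end{equation}

\emph{The conjugacy.} Given $0<\epsilon<1$, choose increasing homeomorphisms $\sigma_0,\sigma_1$ of $\R$, commuting with the unit translation, such that
\[
\sigma_0(-\tfrac\eta3)=\epsilon-1,\quad \sigma_0(0)=0,\quad \sigma_1(\tfrac1q+\tfrac{7\eta}6)=0,\quad \sigma_1(\tfrac1q+\tfrac{4\eta}3)=1-\epsilon .
\]
Let $\xi_i(x)\in[0,1]$ be a periodic bump function supported in $N_i$ and equal to $1$ on $\ell_i$. For large $H$, set
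\[
\psi(x,y)=y+\xi_0(x)\bigl(\sigma_0(y)-H-y\bigr)+\xi_1(x)\bigl(\sigma_1(y)+H-y\bigr).
\]
This is increasing in $y$, so $h(x,y)=(x,\psi(x,y))$ belongs to $DT_0$. The map $F=hG_2h^{-1}$ has $\rho_V(F)=\{1/q\}$ and $\phi_n(hz)=\psi(G_2^nz)-\psi(z)$.

If $z\in N_0$ and $G_2z\in N_1$, then (\ref{zone}) gives $\psi(z)\ge-H$ and $\psi(G_2z)\le H$. For all other $z$, we have $\phi_1(hz)\le H+O(1)$ as $H\to\infty$. So $\max\phi_1\le2H$ for large $H$. On the other hand, for $n=mq$,
\[
\phi_n(hu)=m+2H+2-2\epsilon\ \ge\ \max\phi_1+\frac{n-1}q+2+\frac1q-2\epsilon .
\]
Since $\epsilon$ is arbitrary, the theorem follows. \qed

\subsection{Proof of theorem \ref{identity}}

Suppose that $\max\phi_n-nb$ is unbounded. The same is then true for every positive power of $F$. Passing to a power, we may assume that the endpoints $(\omega_1,b)$ and $(\omega_2,b)$ of the segment satisfy
\begin{equation}\label{gap}
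|\omega_1-\omega_2|>16 .
\end{equation}
We will show that both $\omega_1$ and $\omega_2$ are close to the mean of $\kappa'$.

Let $A=\max|\phi_1-b|+1$ and $B=\max|x\circ F-x|$. We use Section 2 with rational $\beta\in\,]b,b+1[$, so that $|\phi_1-\beta|\le A$ and $d\le A$. The functions $\kappa,\kappa'$ now have period $1$. The \emph{width} of a path in the plane is the length of its projection to the $x$-axis.

\begin{lemma}\label{conf}
For every $J>0$ there is $K(J)$ with the following property. For all $\beta$ close enough to $b$, we have $L>J$, and for every $t$, each path in $V_t\cap\{y\le t+J\}$ or in $U_t\cap\{y\ge t-J\}$ has width at most $K(J)$.
\end{lemma}

\begin{proof}
Choose $z$ and $m$ with $\phi_m(z)-mb>2J+2$. For $\beta$ close to $b$ we have $\phi_m(z)-m\beta>2J+1$, and so $L>J$. Follow the $F^m$-image of the downward vertical ray from $z$ until its height has first dropped by $J+1$. This gives an arc $\gamma$ which does not depend on $\beta$, and every $w\in\gamma+\Z^2$ satisfies
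\[
\phi_m(F^{-m}w)-m\beta>J .
\]
Every $w\in V_t\cap\{y\le t+J\}$ satisfies $\phi_n(w)-n\beta\ge L-J$ for some $n\geq0$. By the definition of $L$, no point satisfies both inequalities. So a path in $V_t\cap\{y\le t+J\}$ misses $\gamma+\Z^2$.

Some vertical translate of $\gamma$ crosses the strip $\{t\le y\le t+J\}$, and so do its horizontal translates. Hence the width of the path is at most that of $\gamma$ plus $1$. The case of $U_t$ is the mirror image.
\end{proof}

From now on $\beta$ is so close to $b$ that Lemma \ref{conf} applies with $J=A+4$. In particular $L>A+4>d+2$.

\begin{lemma}\label{euclid}
\begin{enumerate}
\item[(i)] If $z$ is joined to $\{y<t\}$ by a path of width at most $K$ missing $V_t$, then $z\in\cD_t$ and $|P_t(z)-x(z)|\le K+2$. The mirror statement holds for $\{y>t\}$, $U_t$, $\cE_t$ and $Q_t$.
\item[(ii)] If $z\in\cD_t$, then $|P_{t+\beta}(Fz)-P_t(z)|\le B+3$. If $z\in\cE_t$, then $|Q_{t+\beta}(Fz)-Q_t(z)|\le B+3$.
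\end{enumerate}
\end{lemma}

\begin{proof}
(i) On $\{y<t\}$ we have $P_t=\lfloor x-x(w_t)\rfloor$, hence $-2<P_t-x\le0$. The path can meet $S^j\lambda_t$ only on its vertical ray, at abscissa $j+x(w_t)$. So if $[x_1,x_2]$ is the projection of the path, the values of $P_t$ along it stay in $]x_1-2,x_2]$.

(ii) Let $\lambda=\lambda_{t+\beta}$, $\lambda'=F\lambda_t$ and $\Delta=P(\lambda,\cdot)-P(\lambda',\cdot)$. By (\ref{inv}) it suffices to bound $\Delta$ on $\cD_{t+\beta}$. This set misses the upper parts of $\lambda,\lambda'$ and contains their open lower parts $r,r'$, with
\[
r\subset\{0\le x<1\},\qquad r'\subset\{-B\le x<B+1\}.
\]
So $r'$ can meet $S^j\lambda$ only if $|j|<B+1$, and far down on $r'$ the value of $P(\lambda,\cdot)$ lies in $]-B-2,B+1[$. Therefore it lies in this interval on all of $r'$, where $P(\lambda',\cdot)=0$. The same argument applies on $r$ with the lines exchanged. Thus $|\Delta|\le B+2$ on $r\cup r'$ and its horizontal translates.

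Join any other point of $\cD_{t+\beta}$ to these rays inside $\cD_{t+\beta}$, stopping at the first contact. Along this path $\Delta$ is constant, except for a jump of at most $1$ at the endpoint.
\end{proof}

Put $K_1=K(A+4)+3$ and $K_2=4K_1+4B+10$. These constants do not depend on $\beta$.

\begin{lemma}\label{sums}
There is a number $\sigma=\sigma(\beta)$, with $|\sigma|\le B+4$, such that for all $t\in\R$ and $n\ge1$,
\[
\Bigl|\sum_{i=0}^{n-1}\kappa(t+i\beta)-n\sigma\Bigr|\le2n+4K_1,\qquad \Bigl|\sum_{i=0}^{n-1}\kappa'(t+i\beta)-n\sigma\Bigr|\le2n+4K_1 .
\]
\end{lemma}

\begin{proof}
Suppose $A+2<s-t\le A+3$. Follow $\mu_s$ down from $z_s$ until it first reaches height $t-1$. This path misses $V_t$ and has width at most $K(A+4)$. So $|c(s,t)|\le K_1$ by Lemma \ref{euclid}(i). Summing Lemma \ref{key}, we get
\begin{equation}\label{cmp}
\Bigl|\sum_{i=0}^{n-1}\kappa(t+i\beta)-\sum_{i=0}^{n-1}\kappa'(s+i\beta)\Bigr|\le n+2K_1 .
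\end{equation}
By periodicity, (\ref{cmp}) holds for all $s$ and $t$.

Write $\beta=p/q$ and let $\sigma$ be the mean of $\kappa'$ on $\frac1q\Z/\Z$. Averaging (\ref{cmp}) over $s$ in this set gives the first estimate, with error $n+2K_1$. A second use of (\ref{cmp}) gives the other one. Finally, Lemmas \ref{transport}(ii) and \ref{euclid}(ii), applied to the point $w_{s-A-3}\in\cE_s$, show that $|\kappa'(s)|\le B+4$ for all $s$.
\end{proof}

We now follow an orbit $\zeta_n=F^n\zeta$, using $P$ when it is high and $Q$ when it is low. Given levels $t_n=t_0+n\beta$, define
\[
X_n=P_{t_n}(\zeta_n)+Q_{t_n}(\zeta_n)-x(\zeta_n).
\]
Call the time $n$ \emph{high} if $y(\zeta_n)-t_n>2A+1$, \emph{low} if $y(\zeta_n)-t_n<-2A-1$, and \emph{central} otherwise.

\begin{lemma}\label{track}
Suppose that $\zeta_{n'}\in\cD_{t_{n'}}$ and $\zeta_{n''}\in\cE_{t_{n''}}$, where $N=n''-n'>0$. If $[n',n''[$ contains $m$ central times, then
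\[
|X_{n''}-X_{n'}-N\sigma|\le5N+(m+1)K_2 .
\]
\end{lemma}

\begin{proof}
By (\ref{inv}), $\zeta_n\in\cD_{t_n}\cap\cE_{t_n}$ for all $n\in[n',n'']$.

If $n$ is high, then $y(\zeta_{n+1})>t_{n+1}+A+1$, so Lemma \ref{transport}(i) applies. Also $Q-x\in\,]-2,0]$ at both times $n$ and $n+1$. Hence $|X_{n+1}-X_n-\kappa(t_n)|\le3$. If $n$ is low, Lemma \ref{transport}(ii) gives in the same way $|X_{n+1}-X_n-\kappa'(t_n)|\le3$. If $n$ is central, Lemma \ref{euclid}(ii) gives $|X_{n+1}-X_n-\sigma|\le4B+10$.

A high time is never adjacent to a low one. So the noncentral times form at most $m+1$ intervals, each entirely high or entirely low. Apply Lemma \ref{sums} to each interval and add.
\end{proof}

It remains to choose the levels so that central times are rare and $X_n$ is close to $x(\zeta_n)$ at both ends. Fix an integer $R\ge(4A+3)K_2$, and put $J=2R+5$ and $N_0=K_2+2K(J)+8$.

Let $\omega\in\{\omega_1,\omega_2\}$. Since $(\omega,b)$ is an extreme point of $\rho(F)$, it is the rotation vector of an ergodic measure. By Atkinson's theorem \cite{At}, the Birkhoff sums of an integrable real function of mean zero over an ergodic system return arbitrarily close to $0$ infinitely often, almost everywhere. Together with Birkhoff's theorem, this gives a point $\zeta$ and times $0=n_0<n_1<n_2$ such that $|\phi_{n_i}(\zeta)-n_ib|\le1$ for each $i$ and, for $i<j$,
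\begin{equation}\label{times}
n_j-n_i\ge N_0,\qquad |x(\zeta_{n_j})-x(\zeta_{n_i})-(n_j-n_i)\omega|\le n_j-n_i .
\end{equation}
Make these choices for both values of $\omega$. Only then fix $\beta$, so close to $b$ that Lemma \ref{conf} also applies to $J$ and that $n_2(\beta-b)\le1$ for both orbits. With $\tau_n=y(\zeta)+n\beta$, we have $|y(\zeta_{n_i})-\tau_{n_i}|\le2$.

Let $n\in\{n_0,n_1,n_2\}$ and $t^\pm=\tau_n\pm(R+2)$. The closed sets $U_{t^+}$ and $V_{t^-}$ are disjoint, because $t^+-t^-<J<L$. We claim that $\zeta_n$ is joined by a path of width at most $K(J)$
\begin{enumerate}
\item[(I)] to $\{y<t^-\}$, missing $V_{t^-}$; or
\item[(II)] to $\{y>t^+\}$, missing $U_{t^+}$.
\end{enumerate}
Indeed, move vertically upwards from $\zeta_n$ until first meeting $U_{t^+}\cup V_{t^-}$ or the height $t^++1$. If we meet $U_{t^+}$, continue inside it until first reaching height $t^--1$, which gives (I). If we meet $V_{t^-}$, continue inside it until first reaching height $t^++1$, which gives (II). In both cases Lemma \ref{conf} bounds the width. If we meet neither set, the vertical segment gives (II).

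Two of the three times, say $n'<n''$, satisfy the same alternative. Put $N=n''-n'$. For an integer $l\in[3,R+2]$, use the levels $t_n=\tau_n-l$ in case (I), and $t_n=\tau_n+l$ in case (II).

In case (I), at the times $n'$ and $n''$ we have $t^-\le t_n<y(\zeta_n)$, and the path misses $V_{t_n}\subset V_{t^-}$. So Lemma \ref{euclid}(i) gives
\[
\zeta_n\in\cD_{t_n}\cap\cE_{t_n},\qquad |X_n-x(\zeta_n)|\le K(J)+4\qquad(n=n',n'').
\]
The same holds in case (II), by symmetry.

Each time is central for at most $4A+3$ of the $R$ values of $l$. So for some $l$, the interval $[n',n''[$ contains at most $(4A+3)N/R\le N/K_2$ central times. Lemma \ref{track} now yields
\[
|x(\zeta_{n''})-x(\zeta_{n'})-N\sigma|\le6N+K_2+2K(J)+8\le7N .
\]
By (\ref{times}), $|\omega-\sigma|\le8$. This holds for $\omega_1$ and $\omega_2$ with the same $\sigma$, which contradicts (\ref{gap}). \qed

\subsection{Proof of corollary \ref{FM}}

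After conjugation by an element of $SL(2,\Z)$, we may assume that $\rho(F)=[\omega_1,\omega_2]\times\{\alpha\}$ with $\omega_1<\omega_2$. Theorem \ref{identity}, applied to $F$ and to its conjugate by $z\mapsto-z$, shows that $|\phi_n-n\alpha|$ is uniformly bounded.

With the coordinates exchanged, \cite[Theorem 1.1]{PS} states that if the rotation set has this form and $\alpha$ is irrational, then $|\phi_n-n\alpha|$ is not uniformly bounded. So $\alpha$ is rational, and the segment contains rational points. \qed

\end{document}
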